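\documentclass{amsart}

\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Maps with one-point fibers]{Maps of optimal waist with many one-point fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23}
\begin{abstract}
For $n>q>1$ we construct smooth maps from $S^n$ to $\R^q$ such that no fiber is larger than an equatorial $S^{n-q}$, and most of the sphere is covered by fibers that are single points. To show that this is best possible, we prove the sharp waist inequality for the Hausdorff measure of the fibers of an arbitrary continuous map. We also prove that if all fibers have finite volume, then the large fibers cover an open set.
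\end{abstract}
\maketitle

Fix integers $n>q\geq 1$, put $k=n-q$, and let $p:S^n\to\R^q$ be the projection of the unit sphere onto the last $q$ coordinates. The largest fiber of $p$ is an equator $S^k$, and according to the waist inequality every continuous map $f:S^n\to\R^q$ has a fiber at least this large. For $q=1$ the map $p$ also maximizes the volume covered by small fibers \cite[Theorem 4]{ag}. Alpert and Guth \cite{ag} showed that this fails for $q>1$. For each $\varepsilon>0$ they constructed a continuous map whose fibers of $k$-volume at most $\varepsilon$ cover all but $\varepsilon$ of $S^n$, and whose other fibers have $k$-volume at most an unspecified constant $C_{n,q}$. We lower $C_{n,q}$ to its optimal value, shrink the small fibers to points, and make the map smooth. We write $\Vol_j$ for $j$-dimensional Hausdorff measure, and $A_t$ for the $t$-neighborhood of $A$ in $S^n$.

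\begin{theorem}\label{main-thm}
Let $n>q>1$ and $\varepsilon>0$. There is a $C^\infty$ map $f:S^n\to\R^q$ with the following properties:
\begin{enumerate}
\item The fibers that consist of one point cover all but $\varepsilon$ of the volume of $S^n$. The other nonempty fibers are smoothly embedded $k$-spheres.
\item One fiber is an equator, and all others have $k$-volume less than $\Vol_k S^k$.
\item For all $y\in\R^q$ and $t>0$ we have $\Vol_n(f^{-1}(y)_t)\leq\Vol_n(S^k_t)$.
\item Some homeomorphism of $S^n$ carries the fibers of $p$ to the fibers of $f$.
\end{enumerate}
\end{theorem}

The bound in property 3 is optimal, because Gromov \cite{gromov03} proved that every continuous map has a fiber satisfying the reverse inequality for all $t$; see also \cite{memarian11}. His theorem bounds the Minkowski content of a fiber, which can exceed its Hausdorff measure. For Hausdorff measure, the sharp waist inequality is known for generic smooth maps \cite{almgren65} and for odd maps \cite{ahk}, and it is known with a smaller constant for all continuous maps \cite{gromov83}. The sharp inequality for all continuous maps is stated as an open problem in the introduction of \cite{ahk}, and we know of no earlier solution. We prove it in the appendix, together with a stronger statement that rules out $\varepsilon=0$.

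\begin{theorem}\label{waist-thm}
Let $n>q\geq1$, and let $f:S^n\to\R^q$ be continuous.
\begin{enumerate}
\item There is a point $y\in\R^q$ with $\Vol_k f^{-1}(y)\geq\Vol_k S^k$.
\item Suppose that every fiber has finite $k$-volume, and let $0\leq v<\Vol_k S^k$. Then $\{y:\Vol_k f^{-1}(y)>v\}$ has nonempty interior. In particular, the fibers of $k$-volume greater than $v$ cover a nonempty open subset of $S^n$.
\end{enumerate}
\end{theorem}

The two theorems determine the exact range in which the theorem of Alpert and Guth holds. Let $q>1$, $0\leq v<\Vol_kS^k$, $\varepsilon\geq0$, and $C<\infty$. A continuous map whose fibers all have volume at most $C$, and whose fibers of volume at most $v$ cover all but $\varepsilon$ of $S^n$, exists if and only if $C\geq\Vol_kS^k$ and $\varepsilon>0$.

Below, $D$ is the closed unit ball in $\R^{k+1}$, and $\T=\R/2\pi\mathbb{Z}$. A point counts as a sphere of radius $0$.

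The main case of Theorem~\ref{main-thm} is $q=2$. There $S^n$ is a union of hemispheres $D\times\{\phi\}$, $\phi\in\T$, which share the boundary $S^k$ and which we call \emph{pages}. The fibers of $p$ are the concentric spheres in the pages. We first move the spheres within each page so that they shrink to a point $c(\phi)$, which runs quickly around $D$ as $\phi$ varies. We then bend the pages slightly, so that they spread apart near these points and crowd together elsewhere. Repeating this at all scales turns the curve of one-point fibers into a curve of nearly full volume. The recursion on boxes separated by thin gaps is in the spirit of Osgood's curve \cite{osgood} and of the tree maps in \cite{ag}.

\begin{lemma}\label{box-lem}
Let $B\subset D$ be the closed ball of radius $R\in(0,1)$ about $0$, and let $\eta,\delta>0$. There are a homeomorphism $\Phi$ of $D\times\T$ and a nowhere dense compact set $C\subset\T$ with the following properties:
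\begin{enumerate}
\item $\Phi$ is the identity near $\del D\times\T$, and it is a local diffeomorphism outside $\{0\}\times C$.
\item $\Phi(\{0\}\times C)$ covers all but $\delta$ of the Lebesgue measure of $B\times\T$.
\item The image under $\Phi$ of each set $\{|z|=r\}\times\{\phi\}$ has the form
\[\{(z,\phi+\xi(z)):z\in S\},\]
where $S\subset D$ is a Euclidean sphere of radius $r$, and $\xi:D\to\R$ is an $\eta$-Lipschitz function that vanishes outside $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose smooth functions $\beta_0,\beta_1,\ldots:[0,1]\to[0,1]$, each equal to $1$ near $0$. We require that $\beta_0$ vanishes near $1$, that $R\max|\beta_0'|<1$, and that $\beta_j$ vanishes on $[2^{-j},1]$ for $j\geq1$. Put $d_0=R$, and for $j\geq1$ choose $0<d_j\leq2^{-j}$ so small that
\[\lambda=\sum_{j\geq0}d_j\max|\beta_j'|<1.\]
Choose $\delta_j\in(0,\frac12)$ such that $\prod_j(1-\delta_j)(1-2\delta_j)\geq1-\delta/|B\times\T|$, where $|\cdot|$ is Lebesgue measure.

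We recursively construct smooth maps $h_j:D\times[0,2\pi]\to[0,2\pi]$ and $c_j:[0,2\pi]\to B$, and finitely many \emph{boxes} of level $j$. Such a box is a triple $(Q,I,J)$, where $Q\subseteq B$ is a closed cube or ball lying within distance $d_j$ of its center, and $I,J\subseteq[0,2\pi]$ are closed intervals. We maintain three conditions:
\begin{itemize}
\item Each $h_j(z,\cdot)$ is an increasing diffeomorphism of $[0,2\pi]$.
\item Different boxes of level $j$ have disjoint intervals $J$.
\item For each box of level $j$, the map $c_j$ sends $J$ to the center of $Q$, and $h_j(z,\cdot)$ maps $J$ affinely onto $I$ for all $z\in Q$.
\end{itemize}
At level $0$ we take $h_0(z,\phi)=\phi$, $c_0=0$, and the single box $(B,[0,2\pi],[0,2\pi])$.

Let $(Q,I,J)$ be a box of level $j$. In the interior of $Q$ choose disjoint closed cubes $Q_1,\ldots,Q_N$ of diameter at most $d_{j+1}$ that cover at least a fraction $1-\delta_j$ of $Q$. Choose smooth functions $\chi_a:D\to[0,1]$, with disjoint supports in the interior of $Q$, such that $\chi_a=1$ on $Q_a$. Choose disjoint closed intervals $A_1,\ldots,A_N\subset(0,1)$. Let $\psi_a$ be a diffeomorphism of $[0,1]$ that is the identity near both ends and maps $A_a$ affinely onto $[\delta_j,1-\delta_j]$. For a large integer $M$, identify both $I$ and $J$ with $[0,M]$ by increasing affine maps. In these coordinates $h_j(z,\phi)=\phi$ on $Q\times J$, and there we set
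\[h_{j+1}(z,l+s)=l+s+\sum_{a=1}^N\chi_a(z)\bigl(\psi_a(s)-s\bigr),\qquad l=0,\ldots,M-1,\quad s\in[0,1].\]
The derivative in $s$ is a convex combination of positive numbers, so it is positive. The new boxes are
\[\bigl(Q_a,\ l+[\delta_j,1-\delta_j],\ l+A_a\bigr).\]
On $J$, let $c_{j+1}$ be a smooth path in $Q$ that agrees with $c_j$ near both ends and sends each $l+A_a$ to the center of $Q_a$. We do this for every box of level $j$, and elsewhere we put $h_{j+1}=h_j$ and $c_{j+1}=c_j$.

In the original coordinates, both $h_{j+1}-h_j$ and its gradient in $z$ are $O(1/M)$. So we may choose $M$ such that the new intervals $J$ have length at most $2^{-j}$ and
\[|h_{j+1}-h_j|\leq2^{-j},\qquad|\nabla_z(h_{j+1}-h_j)|\leq2^{-j-1}\eta.\]
We also have $|c_{j+1}-c_j|\leq d_j$. Thus $h_j$ and $c_j$ converge uniformly to maps $h$ and $c$, and each function $\xi=h(\cdot,\phi)-\phi$ is $\eta$-Lipschitz and vanishes outside $B$. Nothing is changed near $\phi=0$ or $\phi=2\pi$, so we may pass to $\T$. Taking unions over the boxes of level $j$, define
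\[C=\bigcap_j\bigcup J,\qquad K'=\bigcap_j\bigcup\,(Q\times J),\qquad K=\bigcap_j\bigcup\,(Q\times I).\]
Then $C$ is compact and nowhere dense, and $K'=\{(c(\phi),\phi):\phi\in C\}$. By the choice of the $\delta_j$, the set $K$ covers all but $\delta$ of $B\times\T$.

Near a point outside $K'$, the map $h$ agrees with some $h_j$. In particular the nondecreasing function $h(z,\cdot)$ has positive derivative outside $C$, so it is strictly increasing. Hence $H(z,\phi)=(z,h(z,\phi))$ is a homeomorphism of $D\times\T$ and a local diffeomorphism outside $K'$. It maps each $Q\times J$ onto $Q\times I$, so $H(K')=K$.

To move the spheres within the pages, put
\[\gamma(\phi,r)=\sum_{j\geq0}\beta_j(r)\bigl(c_{j+1}(\phi)-c_j(\phi)\bigr),\qquad\Gamma(z,\phi)=\bigl(z+\gamma(\phi,|z|),\phi\bigr).\]
The map $\gamma$ is continuous, is $\lambda$-Lipschitz in $r$, and vanishes for $r$ near $1$. Since $\lambda<1$, the map $\Gamma$ is a homeomorphism of $D\times\T$, and it sends $\{|z|=r\}\times\{\phi\}$ to a sphere of radius $r$ in the same page. Since $\gamma(\phi,0)=c(\phi)$, it sends $\{0\}\times C$ onto $K'$. Near any point outside $\{0\}\times C$ the sum has only finitely many nonzero terms, and each $\beta_j(|z|)$ is smooth in $z$, so $\Gamma$ is a local diffeomorphism there. We take $\Phi=H\circ\Gamma$.
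\end{proof}

The next lemma says that a small sphere may be bent slightly without becoming larger than the equator. Radii of round spheres in $S^n$ are measured in $\R^{n+1}$.

\begin{lemma}\label{size-lem}
Every round $k$-sphere $F\subset S^n$ of radius less than $1$ satisfies
\[\Vol_kF<\Vol_kS^k,\qquad\Vol_n(F_t)\leq\Vol_n(S^k_t)\quad\text{for all }t>0.\]
For each $a<1$ there is $\eta>0$ such that the same holds for $F=\Psi(S)$, whenever $S$ is a round $k$-sphere of radius at most $a$ and $\Psi$ is a $(1+\eta)$-bi-Lipschitz homeomorphism of $S^n$.
\end{lemma}

\begin{proof}
The inequality for $\Vol_k$ holds as soon as $(1+\eta)a<1$. For the other we may assume $t\leq\frac\pi2$, since otherwise $S^k_t=S^n$. After a rotation, a round sphere has the form
\[S=\{(u\cos\alpha_0,\sin\alpha_0,0):u\in S^k\}\subset\R^{k+1}\times\R\times\R^{q-1},\qquad 0\leq\alpha_0\leq\tfrac\pi2.\]
Write a uniformly random point of $S^n$ as $x=(\rho u\cos\alpha,\rho\sin\alpha,x')$, with $\rho\geq0$, $u\in S^k$, and $|\alpha|\leq\frac\pi2$. Then $\alpha$ is independent of $\rho$ and has density proportional to $\cos^k\alpha$, and $\cos\dist(x,S)=\rho\cos(\alpha-\alpha_0)$. Given $\rho$, the condition $x\in S_t$ therefore says that $|\alpha-\alpha_0|<t'$, where $t'\in[0,\frac\pi2]$ depends only on $\rho$ and $t$. For $\alpha_0,t'>0$, the probability of this event divided by its value at $\alpha_0=0$ is less than $1$. This proves the first statement. The ratio extends continuously to $t'=0$ with value $\cos^k\alpha_0$. By compactness there is $\theta<1$ such that $\Vol_n(S_t)\leq\theta\Vol_n(S^k_t)$ whenever $\cos\alpha_0\leq a$ and $t\leq\frac\pi2$.

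For compact $A\subset S^n$ and $L\geq1$ we have $\Vol_n(A_{Lt})\leq L^n\Vol_n(A_t)$. For finite $A$ this follows by using polar coordinates in each Voronoi cell, and the general case follows by approximation. With $L=1+\eta$ we have $\Psi(S)_t\subseteq\Psi(S_{Lt})$, so
\[\Vol_n(\Psi(S)_t)\leq L^{2n}\theta\Vol_n(S^k_t).\]
It suffices to choose $\eta$ with $L^{2n}\theta\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
We begin on $S^{k+2}\subset\R^{k+1}\times\mathbb{C}$, which we parametrize by
\[D\times\T\to S^{k+2},\qquad(z,\phi)\mapsto\frac{\bigl(2z,\,(1-|z|^2)e^{i\phi}\bigr)}{1+|z|^2}.\]
This collapses $\del D\times\T$ to the equator $S^k$ and is a diffeomorphism elsewhere. On each page $z$ is a stereographic coordinate, so Euclidean spheres in $D$ become round spheres. The metric is
\[\frac{4|dz|^2+(1-|z|^2)^2\,d\phi^2}{(1+|z|^2)^2}.\]
Thus, for $\xi$ as in Lemma~\ref{box-lem}, the shear $\Psi_\xi(z,\phi)=(z,\phi+\xi(z))$ and its inverse $\Psi_{-\xi}$ are $(1+\eta)$-Lipschitz maps of $S^{k+2}$.

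Choose $R$ and $\delta$ such that any set covering all but $\delta$ of $B\times\T$ covers all but a fraction $\varepsilon/\Vol_nS^n$ of $S^{k+2}$. The spheres in $D$ that meet $B$ form a compact family. This family does not contain $\del D$, which is the only great $k$-sphere in a page, so its members have radius at most some $a<1$ as round spheres in $S^{k+2}$. Choose $\eta$ by applying Lemma~\ref{size-lem} in $S^n$ to this $a$, and then apply Lemma~\ref{box-lem}.

The map $\Phi$ descends to a homeomorphism of $S^{k+2}$. Let $f_0:S^{k+2}\to\mathbb{C}=\R^2$ be $\Phi^{-1}$ followed by the projection to $\mathbb{C}$. Its nonempty fibers are the sets $\Psi_\xi(S\times\{\phi\})$ from property 3 of Lemma~\ref{box-lem}. They are smooth spheres if $r>0$ and points if $r=0$, and the one-point fibers cover $K=\Phi(\{0\}\times C)$. If $S$ misses $B$, the fiber is round, and it is a great sphere only if $r=1$. If $S$ meets $B$, the fiber is the image under $\Psi_\xi$ of a round sphere of radius at most $a$.

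The map $f_0$ is smooth outside $K$, and we now make it smooth everywhere without changing its fibers. Let $g$ be one of its two coordinates. The set $g(K)$ equals $\cos C$ or $\sin C$, so it is compact and nowhere dense. Choose smooth nondecreasing functions $\ell_1,\ell_2,\ldots:\R\to\R$ such that each $\ell_i'$ has compact support in $\R\setminus g(K)$ and the sets $\{\ell_i'>0\}$ cover $\R\setminus g(K)$. Each $\ell_i\circ g$ is locally constant near $K$, and hence smooth. If $\varepsilon_i>0$ decrease fast enough, then $\ell=\sum\varepsilon_i\ell_i$ is a strictly increasing function, and $\ell\circ g=\sum\varepsilon_i\,\ell_i\circ g$ converges in $C^\infty$. Doing this for both coordinates gives a smooth map $f_1$ with the same fibers as $f_0$.

Finally, write the points of $S^n$ as $(x,w)\in\R^{k+3}\times\R^{q-2}$, and define
\[f(x,w)=\Bigl(e^{-1/|x|^2}f_1\bigl(x/|x|\bigr),\,w\Bigr),\qquad f(0,w)=(0,w).\]
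This map is smooth. Its nonempty fibers are the points $(0,w)$ and the sets $\bigl(\sqrt{1-|w|^2}\,F\bigr)\times\{w\}$, where $F$ is a fiber of $f_1$. If $(x,w)$ is uniformly distributed then so is $x/|x|$, so property 1 holds. Every homeomorphism $\Psi$ of $S^{k+2}$ extends to $S^n$ by $(x,w)\mapsto(|x|\Psi(x/|x|),w)$, and the extension of $\Phi$ gives property 4. The metric of $S^n$ is a warped product with fiber $S^{k+2}$, so the extension of $\Psi_\xi$ is again $(1+\eta)$-bi-Lipschitz. Thus Lemma~\ref{size-lem} applies to every nonempty fiber except the equator, which gives properties 2 and 3.
\end{proof}

\section*{Appendix: The waist inequality for Hausdorff measure}

Here we prove Theorem~\ref{waist-thm}. We follow Gromov's method \cite{gromov03} of cutting the sphere into thin convex pieces whose centers lie in one fiber; see \cite{memarian11} and \cite{klartag} for detailed accounts. We use centroids as centers, and we keep track of the whole tree of cuts when passing to the limit. A center then determines the plane of its piece, and this lets us estimate sets of arbitrary shape at arbitrary small scales.

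From now on $n>q\geq1$, and $\mu$ is the uniform probability measure on $S^n$. Distances are measured in $\R^{n+1}$, which does not affect Hausdorff measure. We write $\omega_j$ for the volume of the unit ball in $\R^j$. The \textbf{\textit{content}} of a set $A$ is
\[\HC(A)=\inf\Bigl\{\sum_i(\diam A_i)^k:A\subseteq\bigcup_iA_i\Bigr\},\]
with the infimum over countable covers. If $P\subset S^n$ has positive measure and lies in a hemisphere, its \textbf{\textit{centroid}} $c(P)$ is the unit vector in the direction of $\int_Px\,d\mu$.

Fix a sequence $V_0,V_1,\ldots$ of $(q+2)$-dimensional subspaces of $\R^{n+1}$ that has every such subspace as a subsequential limit. Let $w$ range over words in the letters $+$ and $-$. Unit vectors $u_w\in V_{|w|}$ determine \textbf{\textit{cells}} by
\[P_\emptyset=S^n,\qquad P_{w\pm}=\{x\in P_w:\pm\langle u_w,x\rangle\geq0\}.\]
The following is Gromov's version of the Borsuk--Ulam theorem with an added parameter, and we prove it by the usual parity argument.

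\begin{lemma}\label{bu-lem}
Let $g:S^n\times\R^q\to\R^q$ be bounded and continuous, and let $i\geq1$. There are a point $y\in\R^q$ and unit vectors $u_w\in V_{|w|}$, for $|w|<i$, such that $\mu(P_w)=2^{-i}$ and $g(c(P_w),y)=y$ whenever $|w|=i$.
\end{lemma}

\begin{proof}
Identify each $V_j$ with $\R^{q+2}$, so that $(u_w)$ ranges over $X=(S^{q+1})^{2^i-1}$. Let $y$ range over a closed ball $Y$ about $0$ of radius greater than $\sup|g|$. For $|w|=i$ put
\[a_w=\mu(P_w)\bigl(1,\ g(c(P_w),y)-y\bigr)\in\R^{q+1},\]
with $a_w=0$ if $\mu(P_w)=0$. This is continuous on $X\times Y$. For $|w|<i$ put $a_w=a_{w+}+a_{w-}$ and $b_w=a_{w+}-a_{w-}$, and write $a_\emptyset=(1,e)$. It suffices to find a zero of the map $((b_w),e)$.

The automorphism group $\mathcal{G}$ of the binary tree of depth $i$ has order $2^{2^i-1}$. It acts on $X$: the flip at $w$ negates $u_w$ and interchanges $u_{w+w'}$ with $u_{w-w'}$ for all $w'$. The action is free, as one sees by looking at a flipped vertex of least depth. The $b_w$ transform in the same way as the $u_w$, and $e$ is invariant. So our map is a section of a vector bundle over $(X/\mathcal{G})\times Y$, whose rank equals the dimension of the base. We get another section by replacing $b_w$ with the first $q+1$ coordinates of $u_w$, and $e$ with $-y$. Its zeros in $X\times Y$ are transverse and form a single orbit. Both sections have $\langle e,y\rangle<0$ on the boundary, so the linear homotopy between them has no zeros there. By homotopy invariance of the number of zeros mod $2$, the first section has a zero.
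\end{proof}

Next we show that a cell has enough mass near its centroid. For $s>0$ let
\[K_s(a)=(1+a^2/s^2)^{-(n+1)/2}.\]
If $X$ is a standard Gaussian vector in $\R^{n+1}$, then $K_s(a)=\E\,e^{-a^2|X|^2/(2s^2)}$. So for an orthogonal projection $\pi$ and a Borel set $P\subseteq S^n$ with cone $\widehat{P}$, polar coordinates give
\begin{equation}\label{gauss}
\int_PK_s(|\pi x|)\,d\mu=\E\bigl[1_{\widehat{P}}(X)\,e^{-|\pi X|^2/(2s^2)}\bigr].
\end{equation}
If $P=S^n$ and $\pi$ has rank $j$, this equals $(s^2/(1+s^2))^{j/2}$. The use of Jensen's inequality at a barycenter in the next proof is familiar from \cite{spingarn} and \cite{mp}.

\begin{lemma}\label{centroid-lem}
Let $P\neq S^n$ be a cell of positive measure, and let $\pi$ be an orthogonal projection of rank $q$ with $\pi c(P)=0$. Then for all $s>0$ we have
\[\frac1{\mu(P)}\int_PK_s(|\pi x|)\,d\mu\geq\Bigl(\frac{s^2}{1+s^2}\Bigr)^{q/2}.\]
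\end{lemma}

\begin{proof}
Put $\lambda=s/\sqrt{1+s^2}$. For $z$ in the image of $\pi$, define
\[X_z=(X-\pi X)+\lambda\pi X+\sqrt{1-\lambda^2}\,z,\qquad G(z)=\mathbb{P}(X_z\in\widehat{P}).\]
The cone $\widehat{P}$ is convex, and marginals of log-concave functions are log-concave \cite{prekopa}, so $G$ is log-concave. Let $Z$ be a standard Gaussian vector in the image of $\pi$, independent of $X$. Then $X_Z$ is standard Gaussian, and $\E[Z\mid X_Z]=\sqrt{1-\lambda^2}\,\pi X_Z$. Hence
\[\E\,G(Z)=\mu(P),\qquad\E[Z\,G(Z)]=\sqrt{1-\lambda^2}\;\pi\,\E[X1_{\widehat{P}}(X)]=0,\]
because the last expectation is a multiple of $c(P)$. Jensen's inequality, applied first to $\log G$ and then to $t\log t$, gives
\[\log G(0)\geq\frac{\E[G(Z)\log G(Z)]}{\E\,G(Z)}\geq\log\mu(P).\]
Since $\lambda^{-2}=1+s^{-2}$, a linear change of variables shows that the right side of \eqref{gauss} equals $\lambda^qG(0)$.
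\end{proof}

\begin{lemma}\label{measure-lem}
Let $g:S^n\times\R^q\to\R^q$ be bounded and continuous. There are a point $y\in\R^q$ and a probability measure $\nu$ concentrated on $\{x:g(x,y)=y\}$ such that every Borel set $A\subseteq S^n$ satisfies
\[\nu(A)\leq3^n\HC(A)\qquad\text{and}\qquad\nu(A)\leq\frac{\Vol_kA}{\Vol_kS^k}.\]
\end{lemma}

\begin{proof}
For each $i$, take $y^i$, $u^i_w$, and $P^i_w$ from Lemma~\ref{bu-lem}. Pass to a subsequence along which $y^i\to y$ and $u^i_w\to u_w$ for every $w$. The cells $P_w$ determined by the $u_w$ satisfy $\mu(P_w)=2^{-|w|}$. For an infinite word $\sigma$, let $\sigma|j$ be its first $j$ letters, and let $N_\sigma=\bigcap_jP_{\sigma|j}$.

We claim that $N_\sigma$ spans a subspace of dimension at most $q+1$. Otherwise its span contains a limit $V$ of subspaces $V_j$, as $j\to\infty$ along some subsequence. Let $n_j=\pm u_{\sigma|j}$, with the sign given by the next letter of $\sigma$. We may assume that $n_j\to u\in V$. Then $\langle u,\cdot\rangle\geq0$ on $N_\sigma$, and $\langle u,x_0\rangle>0$ for some $x_0\in N_\sigma$. Let $\Omega_j$ be the intersection of the cone over $P_{\sigma|j}$ with the closed unit ball. These convex bodies decrease to the truncated cone over $N_\sigma$, so $\min_{\Omega_j}\langle n_j,\cdot\rangle\to0$. For fixed $\tau\in(0,1)$ and large $j$, it follows that $\langle n_j,\cdot\rangle>0$ on $(1-\tau)\Omega_j+\tau x_0\subseteq\Omega_j$. If $(1-\tau)^{n+1}>\frac12$, this is impossible, because $n_j^\perp$ bisects $\Omega_j$. This proves the claim. Enlarge the span of $N_\sigma$ to a subspace $L_\sigma$ of dimension exactly $q+1$ by adjoining standard basis vectors in order. Since $N_\sigma$ is upper semicontinuous in $\sigma$, the map $\sigma\mapsto L_\sigma$ is Borel.

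Now choose $\sigma$ uniformly at random, and consider the triple consisting of $\sigma$, the centroid of $P^i_{\sigma|i}$, and the normalized restriction of $\mu$ to $P^i_{\sigma|i}$. It takes values in a compact metrizable space, where measures have the weak topology. Along a further subsequence it converges in law to a random triple $(\sigma,c,m)$. We have $\E\,m=\mu$, and the following hold almost surely, because they pass to the limit:
\begin{itemize}
\item $g(c,y)=y$, $c\in N_\sigma$, and $m(N_\sigma)=1$.
\item $\int x\,dm$ is a multiple of $c$.
\item $\int K_s(|\pi x|)\,dm\geq(s^2/(1+s^2))^{q/2}$ for all $s>0$ and all orthogonal projections $\pi$ of rank $q$ with $\pi c=0$.
\end{itemize}
Taking $\pi$ to be the projection onto $L_\sigma\cap c^\perp$, we get
\begin{equation}\label{kernel}
\int K_s\bigl(\dist(x,\R c)\bigr)\,dm(x)\geq\Bigl(\frac{s^2}{1+s^2}\Bigr)^{q/2}\qquad\text{for all }s>0.
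\end{equation}
We define $\nu$ to be the law of $c$.

Let $A$ be a Borel set of diameter at most $d$, where $d>0$, and let $x_0\in A$. For $c\in A$ and $x\in S^n$ we have $\dist(x,\R x_0)\leq\dist(x,\R c)+d$. Because $1+(a+1)^2\leq3(1+a^2)$, this gives $K_d(\dist(x,\R c))\leq3^nK_d(\dist(x,\R x_0))$. Integrating \eqref{kernel} over the event $c\in A$, and using $\E\,m=\mu$ and \eqref{gauss}, we find
\[\nu(A)\Bigl(\frac{d^2}{1+d^2}\Bigr)^{q/2}\leq3^n\Bigl(\frac{d^2}{1+d^2}\Bigr)^{n/2}.\]
So $\nu(A)\leq3^nd^k$, which implies the first inequality of the lemma.

For the second inequality, we observe that $c$ determines $\sigma$. Suppose that $\langle u_{\sigma|j},c\rangle=0$ for some $j$. The function $\langle u_{\sigma|j},\cdot\rangle$ does not change sign on $N_\sigma$, and its integral against $m$ is zero, so $m$ is concentrated on $u_{\sigma|j}^\perp$. This has probability zero, since $\E\,m=\mu$ and the countably many hyperplanes $u_w^\perp$ are $\mu$-null. So almost surely the letters of $\sigma$ can be read off in turn as the signs of $\langle u_{\sigma|j},c\rangle$. Thus $L_\sigma=L(c)$ almost surely, for some Borel function $L$, and $\langle u_\emptyset,c\rangle\neq0$.

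Fix $0<\eta<\frac14$. Up to a $\nu$-null set, we may partition $S^n$ into countably many Borel sets $Y$ such that the orthogonal projections onto $L(x)$, for $x\in Y$, are within $\eta$ of each other in operator norm, and such that $\rho=\inf_{x\in Y}|\langle u_\emptyset,x\rangle|>0$. Let $A\subseteq Y$ be a Borel set of diameter at most $d$, where $0<d\leq\eta$. Choose $x_0\in A$, and let $\Pi$ be the orthogonal projection onto the $k$-dimensional space $L(x_0)^\perp$.

If $c\in A$, $x\in N_\sigma$, and $|x-c|\leq t\leq\eta$, then $|\Pi(x-c)|\leq\eta t$. So $x$ lies in
\[U_t=\{x\in S^n:|x-x_0|\leq t+d,\ \dist(\Pi x,\Pi A)\leq\eta t\}.\]
The projection of $U_t$ to $x_0^\perp$ is injective, with Jacobian at least $1-2\eta^2\geq(1+\eta)^{-1}$. Its image lies in the product of a $q$-ball of radius $t+d$ and a subset of $L(x_0)^\perp$ of diameter at most $d+2\eta t$. By the isodiametric inequality, for $t\leq\eta$ we have
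\begin{equation}\label{tube}
\E\bigl[1_A(c)\,m\{x:|x-c|\leq t\}\bigr]\leq\mu(U_t)\leq\frac{(1+\eta)\,\omega_k\omega_q}{\Vol_nS^n}\Bigl(\frac d2+\eta t\Bigr)^k(t+d)^q.
\end{equation}

We compare this with \eqref{kernel}, using the identity $\dist(x,\R c)=\frac12|x-c|\,|x+c|$. If $c\in A$ and $x\in N_\sigma$, then $|x+c|\geq\rho$, since $x$ and $c$ lie on the same side of $u_\emptyset^\perp$. So the points with $|x-c|>\eta$ contribute at most $(2s/(\eta\rho))^{n+1}$ to \eqref{kernel}. The other points satisfy $\dist(x,\R c)\geq|x-c|/(1+\eta)$. Therefore, if $s$ is small enough in terms of $\eta$ and $\rho$,
\[\frac{s^q}{1+\eta}\leq\int_0^\infty m\bigl\{x:|x-c|\leq\min((1+\eta)s\tau,\eta)\bigr\}\,\kappa(\tau)\,d\tau,\qquad\text{where }\kappa=-K_1'.\]
Put $s=d/\sqrt\eta$, integrate over the event $c\in A$, and apply \eqref{tube}. For all $d$ small enough in terms of $\eta$ and $\rho$, we obtain $\nu(A)\leq\theta(\eta)\,\omega_k(d/2)^k$, where
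\[\theta(\eta)=\frac{(1+\eta)^2\omega_q}{\Vol_nS^n}\int_0^\infty\bigl(1+2\sqrt\eta\,(1+\eta)\tau\bigr)^k\bigl((1+\eta)\tau+\sqrt\eta\bigr)^q\kappa(\tau)\,d\tau.\]
By the definition of Hausdorff measure, $\nu\leq\theta(\eta)\Vol_k$ on the Borel subsets of each $Y$. Summing over $Y$ gives the same inequality on all Borel sets. Since $\kappa(\tau)=O(\tau^{-n-2})$, dominated convergence gives
\[\lim_{\eta\to0}\theta(\eta)=\frac{\omega_q}{\Vol_nS^n}\int_0^\infty\tau^q\kappa(\tau)\,d\tau=\frac1{\Vol_nS^n}\int_{\R^q}\frac{dz}{(1+|z|^2)^{(n+1)/2}}.\]
The last integral equals $\pi^{q/2}\,\Gamma(\frac{k+1}2)/\Gamma(\frac{n+1}2)=\Vol_nS^n/\Vol_kS^k$, which completes the proof.
\end{proof}

For part 2 of Theorem~\ref{waist-thm} we will splice together pieces of different fibers, and we need seams that are negligible in every fiber at once. The \textbf{\textit{wall}} of a finite partition of $S^n$ is the union of the boundaries of its parts. We will use the fact that a set of content less than $\delta$ has an open neighborhood of content less than $\delta$.

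\begin{lemma}\label{wall-lem}
Let $f:S^n\to\R^q$ be a continuous map whose fibers have finite $k$-volume. For each $\delta\in(0,1)$ there is a finite Borel partition of $S^n$, into parts of diameter at most $\delta$, whose wall $W$ satisfies $\HC(W\cap f^{-1}(y))<\delta$ for all $y\in\R^q$.
\end{lemma}

\begin{proof}
We show by induction on $j$ that for every $\delta$ and every translate $\Lambda$ of $\R^j\times\{0\}\subseteq\R^q$, some partition works for all $y\in\Lambda$. If $j=0$, there is only one fiber. Only countably many hyperplanes perpendicular to a coordinate axis meet it in positive $k$-volume, so we use a fine grid that avoids them.

Let $j\geq1$. For each $t$, the inductive hypothesis gives a partition that works with $\delta/3$ on $\Lambda\cap\{y_j=t\}$. For a given partition the set of $y$ where the bound fails is compact, so the same partition works for nearby $t$. Hence we can find $\eta>0$, numbers $t_a=t_0+2a\eta$ with $f_j(S^n)\subset(t_0,t_M)$, and partitions $\mathcal{P}_1,\ldots,\mathcal{P}_M$, such that $\mathcal{P}_a$ works with $\delta/3$ whenever $y\in\Lambda$ and $y_j\in[t_{a-1},t_a+\eta]$. Put $\tau_0=t_0$ and $\tau_M=t_M$. For $0<a<M$, let $\tau_a:S^n\to(t_a,t_a+\eta)$ be constant on each part of $\mathcal{P}_a$, with different values on different parts. The new partition consists of the sets
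\[\{x\in Q:\tau_{a-1}(x)\leq f_j(x)<\tau_a(x)\},\qquad Q\in\mathcal{P}_a,\quad1\leq a\leq M.\]

Fix $y\in\Lambda$, and call $a$ active if $y_j\in[t_{a-1},t_a+\eta]$. At most two indices are active. Suppose that $x\in f^{-1}(y)$ lies on the wall of no active $\mathcal{P}_a$, and that $\tau_a(x)\neq y_j$ for all $a$. Then every function $f_j-\tau_a$ has constant sign near $x$, and $x$ is interior to its new part. The points of the fiber with $\tau_a(x)=y_j$ for some $a$ all lie in one part of one $\mathcal{P}_a$. So the new wall meets the fiber in content less than $2\delta/3+(\delta/3)^k\leq\delta$.
\end{proof}

The idea of exchanging one cycle for another in a few small cells at a time, used below, comes from the interpolation arguments of Almgren and Pitts \cite{pitts}.

\begin{proof}[Proof of Theorem~\ref{waist-thm}]
Part 1 is Lemma~\ref{measure-lem} with $g(x,y)=f(x)$ and $A=f^{-1}(y)$.

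For part 2, suppose to the contrary that $G=\{y:\Vol_kf^{-1}(y)\leq v\}$ is dense in $\R^q$. Given $\delta\in(0,1)$, take a partition $Q_1,\ldots,Q_N$ with wall $W$ from Lemma~\ref{wall-lem}. By compactness there are an open set $U\supseteq W$ and $\eta>0$ such that
\begin{equation}\label{seam}
\HC\{x\in U:|f(x)-y|\leq\eta\}<\delta\qquad\text{for all }y\in\R^q.
\end{equation}
The sets $Q_a\setminus U$ are compact and disjoint, so there is a continuous partition of unity $\chi_1,\ldots,\chi_N$ on $S^n$ with $\chi_a=1$ on $Q_a\setminus U$.

Tile $\R^q$ by a grid of cubes of side $\ell=\eta/(3\sqrt q)$, and let the $a$th grid be its translate by $\frac{a\ell}N(1,\ldots,1)$. For each cube $T$ of the $a$th grid, consider the points of $G$ within distance $\eta/3$ of $T$. Among them choose $y_T$ that minimizes $\Vol_k(f^{-1}(y_T)\cap Q_a)$ up to an error of $\delta/N$. Put $\phi_a=\sum_T\psi_T\,y_T$, where $(\psi_T)$ is a partition of unity on $\R^q$ subordinate to the open $\frac{\ell}{3N}$-neighborhoods of these cubes. Then $|\phi_a(y)-y|\leq\eta$ for all $y$. Call $a$ exceptional for $y$ if $y$ is within $\frac\ell{3N}$ of a hyperplane of the $a$th grid. Each coordinate of $y$ accounts for at most one exceptional index, so there are at most $q$ of them. For every other $a$ we have $\phi_a(y)=y_T$, where $T$ is the cube of the $a$th grid that contains $y$.

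Apply Lemma~\ref{measure-lem} to the bounded map $g(x,y)=f(x)+y-\sum_a\chi_a(x)\phi_a(y)$. We obtain a point $y$ and a measure $\nu$ concentrated on
\[Z=\Bigl\{x\in S^n:f(x)=\sum_a\chi_a(x)\phi_a(y)\Bigr\}.\]
By \eqref{seam} we have $\nu(Z\cap U)\leq3^n\delta$. The parts $Q_a$ with $a$ exceptional have total $\nu$-measure at most $q3^n\delta$. Fix $y'\in G$ with $|y'-y|<\eta/3$. If $a$ is not exceptional, then $(Z\cap Q_a)\setminus U$ lies in $f^{-1}(y_T)$, and $y'$ was a competitor in the choice of $y_T$. Hence
\[\Vol_k\bigl((Z\cap Q_a)\setminus U\bigr)\leq\Vol_k\bigl(f^{-1}(y')\cap Q_a\bigr)+\frac\delta N.\]
Summing over these $a$ and using the second inequality of Lemma~\ref{measure-lem}, we conclude that
\[1=\nu(Z)\leq(q+1)3^n\delta+\frac{v+\delta}{\Vol_kS^k}.\]
For small $\delta$ this contradicts $v<\Vol_kS^k$.
\end{proof}

The finiteness hypothesis in part 2 cannot be dropped: for $q>1$ there is a continuous map whose one-point fibers cover almost all of $S^n$. For an open ball $B\subset S^n$, let $u_B$ be the Cantor function of the geodesic distance to $S^n\setminus B$, divided by the radius. It is positive exactly on $B$, and it is locally constant on an open subset of $B$ of full measure. Start with the complement of a point. Inside each chosen ball $B$, choose countably many disjoint balls of at most half the radius, covering almost all of $B$, on each of which $u_B$ is constant. After rescaling so that $\sum_B\max u_B<\infty$, these functions form a continuous map $S^n\to\ell^1$. Almost every point lies in infinitely many chosen balls, and such a point is a fiber by itself. Each ball contributes a segment in a new coordinate direction, attached to the segment of its parent. So the image is a compact real tree, hence a dendrite, and every dendrite embeds in $\R^2$ \cite[Chapter X]{nadler}.

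\end{document}
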